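\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbf P}

\begin{document}

\title{The sharp threshold for simple connectivity of random $2$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Linial--Meshulam complex $Y(n,p)$ has a sharp threshold for simple connectivity at $p=(\gamma n)^{-1/2}$, where $\gamma=256/27$. This was conjectured by Luria and Peled. The transition takes place in a window of relative width at most $n^{-\alpha}$ for some $\alpha>0$.

Below this window the fundamental group contains a free group of rank two and is hyperbolic relative to virtually abelian subgroups. It is hyperbolic with probability tending to one when $p=o(n^{-1/2})$. For $p=cn^{-1/2}$ with $0<c<\gamma^{-1/2}$ we find the limiting probability of hyperbolicity, which lies strictly between zero and one.
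\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to locate, with the correct constant, the point at which a random $2$-complex becomes simply connected, and to describe its fundamental group up to that point. The model is that of Linial and Meshulam \cite{LM}, who showed that its first homology with $\Z/2\Z$ coefficients vanishes at $p=2\log n/n$.

\begin{definition}
The random complex $Y=Y(n,p)$ has vertex set $[n]$, all $\binom n2$ edges, and each triangular face independently with probability $p$. An event holds {\bf asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $n\to\infty$.
\end{definition}

The fundamental group survives much longer than the homology.

\begin{theorem}[Babson, Hoffman and Kahle \cite{BHK}]\label{thm:BHK}
If $p=O(n^{-1/2-\epsilon})$ for a fixed $\epsilon>0$, then $\pi_1(Y)$ is a.a.s.\ nontrivial and hyperbolic. If $np^2-3\log n\to\infty$, then it is a.a.s.\ trivial.
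\end{theorem}

The upper bound was lowered to $O(n^{-1/2})$ by Gundert and Wagner \cite{GW}, and to $\frac12n^{-1/2}$ by Kor\'andi, Peled and Sudakov \cite{KPS}. The best upper bound involves the growth rate $\gamma=256/27$ of Tutte's count of planar triangulations \cite{Tutte}.

\begin{theorem}[Luria and Peled \cite{LP}]
If $c>\gamma^{-1/2}$ is fixed, then $Y(n,cn^{-1/2})$ is a.a.s.\ simply connected.
\end{theorem}

Luria and Peled showed that $(\gamma n)^{-1/2}$ is the sharp threshold for every $3$-cycle to bound an \emph{embedded} disk, and they conjectured that it is also the sharp threshold for simple connectivity. The difficulty is that a null-homotopy may cover a face many times. To our knowledge the lower bound has remained that of Theorem \ref{thm:BHK}. Costa and Farber \cite{CF}, who studied torsion and asphericity in that range, also raised the problem of understanding what happens near $n^{-1/2}$.

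We begin with a quantitative form of the Luria--Peled theorem, obtained by their method.

\begin{theorem}\label{thm:upper}
There is $\alpha>0$ such that $Y$ is a.a.s.\ simply connected whenever $\gamma np^2\ge1+n^{-\alpha}$.
\end{theorem}

The main theorem is the matching lower bound, which proves the conjecture. A torus or Klein bottle \emph{in} $Y$ means a subcomplex homeomorphic to that surface.

\begin{theorem}\label{thm:main}
There is $\alpha>0$ such that the following hold a.a.s.\ whenever $\gamma np^2\le1-n^{-\alpha}$.
\begin{enumerate}
\item $\pi_1(Y)$ contains a free group of rank two.
\item Every torus and every Klein bottle in $Y$ is $\pi_1$-injective.
\item $\pi_1(Y)$ is hyperbolic relative to a finite, possibly empty, family of fundamental groups of tori and Klein bottles in $Y$.
\end{enumerate}
In particular, $\pi_1(Y)$ is hyperbolic if and only if $Y$ contains no torus and no Klein bottle.
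\end{theorem}

One might expect the hyperbolicity in Theorem \ref{thm:BHK} to persist up to the threshold. It does not. Put
$$\Lambda(c)=\sum_T\frac{c^{f_2(T)}}{|\mathrm{Aut}(T)|},$$
where $T$ runs over the isomorphism types of simplicial tori and Klein bottles, and $f_i$ counts simplices of dimension $i$.

\begin{theorem}\label{thm:poisson}
If $p\sqrt n\to c\in[0,\gamma^{-1/2})$, then $\Lambda(c)<\infty$ and
$$\prob\big(\pi_1(Y)\text{ is hyperbolic}\big)\to e^{-\Lambda(c)}.$$
\end{theorem}

Thus $\pi_1(Y)$ is a.a.s.\ non-elementary hyperbolic when $p=o(n^{-1/2})$, and this range cannot be enlarged. We have not optimized $\alpha$, and we do not determine the true width of the critical window or the behavior inside it.

The constant $\gamma$ enters through a deterministic count. The {\bf degree} of an edge is the number of faces containing it. A $2$-complex is {\bf strongly connected} if it is a nonempty union of faces, any two of which are joined by a chain of faces with consecutive ones sharing an edge. For such a complex $X$, or a union of them, let $b(X)$ be the number of edges of degree one and let
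$$s(X)=\sum_e\max\{\deg e-2,0\}.$$
Counting incidences between edges and faces gives
\begin{equation}\label{eq:euler}
2f_0(X)-f_2(X)=2\chi(X)+b(X)-s(X).
\end{equation}

\begin{theorem}\label{thm:count}
There is a constant $C$ such that, for all $N,\kappa\ge1$, there are at most $\gamma^{N/2}(2N)^{C\kappa}$ isomorphism types of strongly connected simplicial $2$-complexes with $N$ faces and $1+b+s+|\chi|\le\kappa$.
\end{theorem}

Our proof of Theorem \ref{thm:main} keeps the plan of \cite{BHK}: exclude small dense subcomplexes, discard redundant faces, study the level sets of the multiplicity of a filling, and pass from local to global. Sorting by multiplicity is also central to Ollivier's work on random groups \cite{Oll}. Each step now has to work for subcomplexes whose size is a power of $n$, and in the presence of tori. Besides Theorem \ref{thm:count}, the main new ingredient is a concave weighting of the level sets.

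Section \ref{sec:upper} proves Theorem \ref{thm:upper}. Section \ref{sec:outline} reduces Theorems \ref{thm:main} and \ref{thm:poisson} to statements about deterministic sparse complexes. The topology of these complexes is treated in Section \ref{sec:homotopy} and their local isoperimetry in Section \ref{sec:iso}. Appendix 1 proves Theorem \ref{thm:count}, and Appendix 2 carries out the local-to-global step. Throughout, $\theta=\gamma np^2$, and implied constants are absolute unless we say otherwise.

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

We use Janson's inequality \cite[Theorem 2.18]{JLR} in the following form. Given a family of sets of faces, let $\mu$ be the expected number of members contained in $Y$. Let $\Delta$ be the expected number of ordered pairs of distinct members which share a face and are both contained in $Y$. Then
\begin{equation}\label{eq:janson}
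\prob(\text{no member is contained in }Y)\le e^{-\mu^2/(\mu+\Delta)}\le e^{-\mu+\Delta}.
\end{equation}

By monotonicity we may assume that $\theta=1+n^{-\alpha}$. Put $k=\lceil n^{2\alpha}\rceil$ and $N=6k+3$. Let $\mathcal D$ be the family of simplicial disks with vertices in $[n]$ and boundary $123$ obtained as follows: join an interior vertex to $1$, $2$ and $3$, and triangulate each of the three resulting triangles with exactly $k$ interior vertices. Each such disk has $N$ faces, and by planarity it determines its central vertex.

By \cite{Tutte}, a triangle has $\frac{2(4k+1)!}{(k+1)!(3k+2)!}=\Theta(\gamma^kk^{-5/2})$ simplicial triangulations with $k$ interior vertices. For $\alpha<1/4$ it follows that
\begin{equation}\label{eq:mu}
\mu\ge\theta^{N/2}n^{-1/2}k^{-O(1)}.
\end{equation}

\begin{lemma}\label{lem:pairs}
Suppose that distinct $D_1,D_2\in\mathcal D$ share $j\ge1$ faces. Put $X=D_1\cup D_2$ and $d=2f_0(D_1\cap D_2)-j-6$. Then
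\begin{enumerate}
\item $d\ge0$, and $j\ge4k$ if $d=0$;
\item $2f_0(X)-f_2(X)=4-d$ and $b(X)+s(X)+|\chi(X)|=O(d+1)$;
\item given $X$ and $d$, there are at most $k^{O(d+1)}$ possible pairs $(D_1,D_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be $D_1\cap D_2$ together with the face $123$. It is a proper subcomplex of the sphere $D_1\cup\{123\}$. Call an edge of $I$ exposed if its degree in $I$ is less than two, and put $P=\sum_{e\in I}(2-\deg_Ie)$. Planarity gives
$$3(j+1)+P=2f_1(I)\le6f_0(I)-12,$$
so $P\le3d+3$. The edges of degree one in $I$ form a nonzero cycle mod $2$, so $P\ge3$ and $d\ge0$. If $d=0$, the faces of $D_1$ missing from $I$ are those inside a $3$-cycle, which is not $123$ because $j\ge1$. That cycle lies in one of the three triangles of $D_1$, so $j\ge4k$.

The identity in (2) follows from $2f_0(D_i)-N=5$. Only exposed edges can have degree greater than two in $X$, so $s(X)\le2P$. Also $b(X)\le3$, and \eqref{eq:euler} bounds $|\chi(X)|$.

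Two faces of $X$ sharing an edge that is not exposed belong to the same disks. Since $X$ is strongly connected, the pair is determined by the exposed edges and by the disks to which each of the at most $4P$ incident faces belongs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemma \ref{lem:pairs} and Theorem \ref{thm:count}, the pairs with given $j$ and $d$ contribute at most $\theta^{N-j/2}n^{-1-d/2}k^{O(d+1)}$ to $\Delta$. With \eqref{eq:mu} this gives
$$\frac{\Delta}{\mu^2}\le k^{O(1)}\theta^{-2k}+\sum_{d\ge1}k^{O(d+1)}n^{-d/2}\le n^{-1/4}$$
for small $\alpha$ and large $n$. Also $\mu\ge n$. By \eqref{eq:janson}, the cycle $123$ bounds a disk except with probability at most $\exp(-n^{1/4}/2)$. So a.a.s.\ every $3$-cycle bounds a disk, and the $3$-cycles generate $\pi_1(Y)$.
\end{proof}

\section{Outline of Theorem \ref{thm:main}}\label{sec:outline}

\subsection{Notation}
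The {\bf strong components} of a complex are its maximal strongly connected subcomplexes. A strongly connected complex $X$ is {\bf closed} if $b(X)=0$.

Let $H$ be the graph with edges $12,13,23,14,24$. Its fundamental group will be the free group in Theorem \ref{thm:main}. For a complex $X$ with vertices in $[n]$, let $b_0(X)$ be the number of its edges of degree one that are not in $H$. Put $\iota(X)=1$ if $X$ contains an edge of $H$, and $\iota(X)=0$ otherwise.

\begin{definition}
Let $K\ge2$. A $2$-complex $Y$ on $[n]$ with complete $1$-skeleton is {\bf $K$-sparse} if every torus and Klein bottle in $Y$ has at most $K^{12}$ faces, and every strongly connected $X\subseteq Y$ with $f_2(X)\le K^{12}$ and $\chi(X)\le2$ satisfies
\begin{align}
s(X)+3\iota(X)&\le2\chi(X)+\tfrac54b_0(X),\label{eq:S1}\\
f_2(X)&\le K(b_0(X)+1).\label{eq:S2}
\end{align}
\end{definition}

\begin{definition}
A face $t$ of a complex $X$ is {\bf redundant} in $X$ if $\partial t$ is null-homotopic in $X$ with the interior of $t$ removed. Let $T$ be empty, or a torus or Klein bottle in $Y$. A {\bf trimming} of $Y$ at $T$ is a complex $Z$ obtained from $Y$ by deleting redundant faces outside $T$, one at a time, until there are none left.
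\end{definition}

A trimming $Z$ contains $T$ and the whole $1$-skeleton, and $\pi_1(Z)\to\pi_1(Y)$ is an isomorphism. A face which is redundant in a subcomplex of $Z$ is redundant in $Z$, and so lies in $T$.

\begin{definition}
A {\bf block} of $Z$ is a subcomplex which is maximal among the closed strongly connected subcomplexes with at most $K^{12}$ faces. A face of $Z$ is {\bf ordinary} if it lies in no block. An edge is {\bf ordinary} if it lies neither in a block nor in $H$.
\end{definition}

A {\bf diagram} in $Z$ is a finite contractible planar $2$-complex $D$ with a map to $Z$ taking each cell homeomorphically onto a simplex. It is {\bf reduced} if no two faces sharing an edge have the same image. By van Kampen's lemma, every null-homotopic closed edge path is the boundary path of a reduced diagram \cite[Chapter V]{LS}.

\subsection{Sketch of proof of Theorem \ref{thm:main}}
Randomness is used only in the first step.

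\begin{lemma}\label{lem:sparse}
If $\alpha>0$ is small enough, $\theta\le1-n^{-\alpha}$ and $K=n^{2\alpha}$, then $Y(n,p)$ is a.a.s.\ $K$-sparse.
\end{lemma}

\begin{proof}
A torus or Klein bottle with $N$ faces has $N/2$ vertices. By Theorem \ref{thm:count}, the expected number of them with more than $K^{12}$ faces is at most $\sum_{N>K^{12}}\theta^{N/2}(2N)^C=o(1)$.

Now consider strongly connected $X$ with $N\le K^{12}$ faces and $\chi\le2$. Put $w=s+3\iota-2\chi\ge-4$. Since $b\le b_0+5$ and $s+|\chi|\le w+6$, we have
$$1+b+s+|\chi|\le\kappa:=12+b_0+w.$$
Suppose that $X$ contains $h$ edges of $H$, with $v$ endpoints in all. By inspection of $H$ we have $h\le2v-3\iota$. Thus \eqref{eq:euler} gives
$$f_0(X)-v-N/2\le\chi+(b_0+h-s)/2-v\le(b_0-w)/2.$$
Given the isomorphism type of $X$ and these $h$ edges, there are at most $(3N)^4n^{f_0(X)-v}$ choices for $X$. So the expected number of $X\subseteq Y$ with given $N$, $b_0$ and $w$ is at most
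\begin{equation}\label{eq:first}
\theta^{N/2}(2N)^{O(\kappa)}n^{(b_0-w)/2}.
\end{equation}
Choose $\alpha$ so that the sum of the middle factor over $N\le K^{12}$ is at most $n^{\kappa/100}$ for large $n$.

If \eqref{eq:S1} fails, then $d=w-b_0$ satisfies $d\ge1$ and $b_0<4d$, so $\kappa\le21d$. The expected number of such $X$ is at most $\sum_{d\ge1}4d\,n^{-d/4}=o(1)$.

If \eqref{eq:S1} holds and \eqref{eq:S2} fails, then $\theta^{N/2}\le\exp(-n^\alpha(b_0+1)/2)$. The other factors in \eqref{eq:first}, summed over $N$ and $w$, give $n^{O(b_0+1)}$. The sum over $b_0$ is again $o(1)$.
\end{proof}

In the next two statements, and in their proofs, $Z$ is a trimming at $T$ of a $K$-sparse complex. The first is proved in Section \ref{sec:homotopy}.

\begin{lemma}\label{lem:top}
\leavevmode
\begin{enumerate}
\item Every connected $X\subseteq Z$ with at most $K^{12}$ faces has $\chi(X)\le1$.
\item Each block has at most $K$ faces and contains no edge of $H$. Distinct blocks share no edge. Every strongly connected $X\subseteq Z$ with $f_2(X)\le K^{12}$ and $b_0(X)=0$ lies in a block.
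\item Each block is a torus, or a Klein bottle, or has fundamental group a free product of cyclic groups. If $T$ is nonempty, it is a block.
\end{enumerate}
\end{lemma}

The second is a linear isoperimetric inequality in which the blocks are free of charge. Its proof occupies Section \ref{sec:iso} and Appendix 2.

\begin{theorem}\label{thm:iso}
There is an absolute constant $K_0$ such that the following holds for $K\ge K_0$. If the boundary path of a reduced diagram in $Z$ traverses ordinary edges $r$ times, then at most $K^6r$ faces of the diagram map to ordinary faces.
\end{theorem}

We use Osin's definition of relative hyperbolicity \cite[Definition 2.35]{Osin}. Let $G$ be the quotient of $F*P_1*\dots*P_k$ by finitely many relators, where $F$ is free of finite rank and each $P_i$ embeds in $G$. Regard the free generators and all elements of the $P_i$ as letters. Then $G$ is hyperbolic relative to $\{P_i\}$ if there is a constant $A$ such that every word of length $\ell$ which is trivial in $G$ equals, in the free product, a product of at most $A\ell$ conjugates of relators and their inverses. Hyperbolic groups may be dropped from the family $\{P_i\}$, and if none remain then $G$ is hyperbolic \cite[Theorem 2.40 and Corollary 2.41]{Osin}.

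\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:sparse} we may assume that $Y$ is $K$-sparse with $K\ge K_0$. Let $Z$ be any trimming, and let $Z_0$ be the union of its $1$-skeleton and its blocks. Let $E$ be the graph formed by a spanning tree of each block and all the edges in no block. It is connected and contains $H$. Attach the blocks to $E$ one at a time. By Lemma \ref{lem:top}(2), each meets the preceding union exactly in its spanning tree. Hence
$$\pi_1(Z_0)=\pi_1(E)*\pi_1(W_1)*\dots*\pi_1(W_k),$$
where $W_1,\dots,W_k$ are the blocks. The group $\pi_1(Y)=\pi_1(Z)$ is the quotient of this by the boundaries of the ordinary faces.

Suppose that a loop in $H$, or in a block, is null-homotopic in $Z$. By Theorem \ref{thm:iso} with $r=0$, it is null-homotopic in $Z_0$. Therefore $\pi_1(H)$ and each $\pi_1(W_i)$ embed in $\pi_1(Y)$. This proves (1). It also proves (2), because a given torus or Klein bottle $T$ is a block of any trimming at $T$.

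A word of length $\ell$ is represented by a loop which traverses ordinary edges at most $A'\ell$ times, where $A'$ depends only on $Z$. If the word is trivial in $\pi_1(Y)$, then by Theorem \ref{thm:iso} it equals in $\pi_1(Z_0)$ a product of at most $K^6A'\ell$ conjugates of relators and their inverses. So $\pi_1(Y)$ is hyperbolic relative to the groups $\pi_1(W_i)$. Finite free products of cyclic groups are hyperbolic, so (3) follows from Lemma \ref{lem:top}(3).

The last assertion follows from (2) and (3), since a hyperbolic group contains no $\Z^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
By Theorem \ref{thm:main} it suffices to find the probability that $Y$ contains no torus or Klein bottle. Such a surface $T$ has $f_2=2f_0$, so its expected number of copies tends to $c^{f_2(T)}/|\mathrm{Aut}(T)|$. By Theorem \ref{thm:count}, the surfaces with more than $N$ faces contribute at most $\sum_{j>N}\theta^{j/2}(2j)^C$ to the expectation. Since $\theta\to\gamma c^2<1$, this tail is small for large $N$, uniformly in large $n$. The same bound shows that $\Lambda(c)<\infty$. We may therefore restrict to surfaces with at most $N$ faces and let $N\to\infty$ at the end. Implied constants may now depend on $N$.

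Let $\mu$ be the expected number of these surfaces. By Harris's inequality, the probability that none occurs is at least $e^{-\mu+o(1)}$. If two distinct ones share a face, their intersection $I$ has an edge of degree less than two. A simple graph on a torus or Klein bottle has $f_1\le3f_0$, so $3f_2(I)<2f_1(I)\le6f_0(I)$. Pairs of a given type thus have expectation $O(n^{f_2(I)/2-f_0(I)})=O(n^{-1/2})$. Hence $\Delta\to0$, and \eqref{eq:janson} gives the matching upper bound.
\end{proof}

\section{Homotopy type of sparse $2$-complexes}\label{sec:homotopy}

Lemma \ref{lem:top} is a relative of the classification of admissible complexes in \cite{BHK}, and of Costa and Farber's classification of minimal cycles \cite[Section 2]{CF}. Those results assume the strict inequality $2f_0>f_2$. We need the case of equality as well, and we give a direct argument.

\subsection{Sheets}
Let $X\subseteq Z$ be closed and strongly connected, and let $\Gamma$ be the graph formed by its edges of degree at least three. Take disjoint copies of the faces of $X$ and glue them along the edges of degree two. The result is a compact surface $\Sigma$ with a map to $X$ which carries $\partial\Sigma$ to $\Gamma$. We call its components $\Sigma_j$ the {\bf sheets} of $X$. Let $\widehat\Sigma_j$ be the closed surface obtained by collapsing each boundary circle of $\Sigma_j$ to a point.

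The space $\Sigma\cup_{\partial\Sigma}\Gamma$ is connected, and $X$ is obtained from it by identifying vertices. Therefore
\begin{equation}\label{eq:chi}
\chi(X)\le\chi(\Sigma)+\chi(\Gamma).
\end{equation}

We shall use that $\pi_1(T)$ is torsion-free, and that no face of $T$ is redundant in $T$. The latter holds because the boundary of a once-punctured torus or Klein bottle is essential.

\begin{lemma}\label{lem:sheets}
If $\widehat\Sigma_j$ is a sphere, then $\Sigma_j$ has a boundary circle which is essential in $\Gamma$. If $\Gamma$ is a forest, possibly empty, then $X$ is homotopy equivalent to a wedge of the surfaces $\widehat\Sigma_j$ and some circles, and $\chi(X)\le1$.
\end{lemma}

\begin{proof}
Suppose that $\widehat\Sigma_j$ is a sphere and that each boundary circle of $\Sigma_j$ is null-homotopic in $\Gamma$. As $\Gamma$ is a graph, each circle is null-homotopic in its own image. After we remove an open face $t$ from $\Sigma_j$, the loop $\partial t$ is a product of conjugates of these circles. So every face of $\Sigma_j$ is redundant in the image of $\Sigma_j$. This image must then lie in $T$, which gives $T$ a redundant face, a contradiction.

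If $\Gamma$ is a forest, contract each of its trees to a point. This preserves the homotopy type, and the result is a connected space obtained from the $\widehat\Sigma_j$ by identifying finitely many points. It is therefore a wedge as claimed, up to homotopy. No $\widehat\Sigma_j$ is a sphere, so $\chi(X)\le1$.
\end{proof}

\begin{lemma}\label{lem:four}
If $X\subseteq Z$ is closed and strongly connected with $s(X)\le4$, then $\chi(X)\le1$.
\end{lemma}

\begin{proof}
If all degrees are even, then $\Gamma$ has at most two edges and Lemma \ref{lem:sheets} applies. Otherwise the edges of odd degree form a nonzero cycle mod $2$. Since $s(X)\le4$, the graph $\Gamma$ is then a cycle of length three or four whose edges all have degree three.

Suppose that $\chi(X)\ge2$. Every sheet has nonempty boundary, so by \eqref{eq:chi} there are two sheets $\Sigma_1,\Sigma_2$ which are disks. Their boundaries wind $a_1$ and $a_2$ times around $\Gamma$, where $|a_1|+|a_2|\le3$. Both numbers are nonzero by Lemma \ref{lem:sheets}, so we may assume that $|a_1|=1$. Then $\Gamma$ is null-homotopic in the image of $\Sigma_1$. Hence every face of $\Sigma_2$ is redundant in the image of $\Sigma_1\cup\Sigma_2$, and so lies in $T$.

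It follows that $\Gamma\subseteq T$ and that $\Gamma^{a_2}$ is trivial in $\pi_1(T)$. Thus $\Gamma$ is null-homotopic in $T$. A face of $\Sigma_1$ outside $T$ would now be redundant in $Z$, so $\Sigma_1$ also maps into $T$. But then the faces of $\Sigma_2$ are redundant in $T$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:top}}
For (1), take a counterexample $X$ with the fewest faces. It is assembled from its strong components and its edges of degree zero by gluing at vertices. So one of its strong components has $\chi\ge2$, and we may assume that $X$ is strongly connected. Removing an open face lowers $\chi$ by one, so $\chi(X)=2$. Collapsing a face through an edge of degree one preserves $\chi$, so $X$ is closed. Now \eqref{eq:S1} gives $s(X)\le4$, contrary to Lemma \ref{lem:four}.

For (2), let $X$ be strongly connected with $f_2(X)\le K^{12}$ and $b_0(X)=0$. By (1) and \eqref{eq:S1},
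\begin{equation}\label{eq:block}
s(X)+3\iota(X)\le2\chi(X)\le2.
\end{equation}
Thus $\iota(X)=0$, so $X$ is closed and lies in a block. Also $f_2(X)\le K$ by \eqref{eq:S2}. If two distinct blocks shared an edge, their union would be closed and strongly connected with at most $2K\le K^{12}$ faces, contrary to maximality.

For (3), let $W$ be a block. By \eqref{eq:block}, $\chi(W)\in\{0,1\}$, and $\Gamma$ has at most two edges, so Lemma \ref{lem:sheets} applies. If $\chi(W)=1$, every $\widehat\Sigma_j$ is a projective plane and $\pi_1(W)$ is a free product of copies of $\Z/2\Z$. If $\chi(W)=0$, then $s(W)=0$ and $W$ is obtained from a closed connected surface $\Sigma\not\cong S^2$ by identifying vertices. Either $W=\Sigma$ is a torus or Klein bottle, or $W\simeq\mathbb{RP}^2\vee S^1$.

Finally, a nonempty $T$ has at most $K^{12}$ faces, so it lies in a block $W$. If $s(W)=0$, then $W=T$ by strong connectivity. Otherwise $\chi(W)=1$, and $\Gamma$ is a single edge of degree four because the edges of odd degree form a cycle mod $2$. The faces of $T$ then form one sheet with $\widehat\Sigma_j\cong T$, which is not a projective plane. This is a contradiction. \qed

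\section{Isoperimetric inequalities}\label{sec:iso}

We now bound the area of a small piece of a reduced diagram. All that we use about the piece is how many times it covers each face.

\begin{definition}
A {\bf weighting} is a function $m$ from the ordinary faces of $Z$ to the nonnegative integers. Let $e$ be an ordinary edge, and list the weights of the faces containing it as $m_1\ge m_2\ge\cdots$, padded with zeros. The {\bf defect} of $m$ at $e$ is
$$\rho(e)=\max\Big\{0,\ m_1-\sum_{j\ge2}m_j\Big\}.$$
We put $\rho(e)=0$ on the other edges, and write $|m|$ and $|\rho|$ for the sums of the values.
\end{definition}

\begin{lemma}\label{lem:local}
If a weighting $m$ is supported on at most $K^{11}/4$ faces, then $|m|=O(K^{5/2}|\rho|^{3/2})$.
\end{lemma}

In \cite{BHK} the boundary length is bounded below by the sum of $b-s$ over the level sets of $m$. This is not enough here, since \eqref{eq:S1} allows $s$ to exceed $b$ by a constant factor. We instead count the $i$th level set with weight
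$$\phi_i=i^{2/3}-(i-1)^{2/3}.$$
The next lemma shows that this discounts $s$ relative to $b$. The price is the exponent $3/2$ in Lemma \ref{lem:local}, and any exponent below $2$ suffices for a local-to-global argument.

\begin{lemma}\label{lem:concave}
If $m_1\ge m_2\ge\cdots$ and $\rho$ are nonnegative integers, finitely many nonzero, and $m_1\le\rho+\sum_{j\ge2}m_j$, then
$$m_1^{2/3}-m_2^{2/3}\le\rho+\tfrac35\sum_{j\ge3}m_j^{2/3}.$$
\end{lemma}

\begin{proof}
Start from $x=m_2$ and add $m_3,m_4,\dots$ in turn. When $m_j$ is added we have $x\ge m_j$. By concavity, $x^{2/3}$ increases by at most $(2^{2/3}-1)m_j^{2/3}\le\frac35m_j^{2/3}$. Adding $\rho$ at the end increases it by at most $\rho^{2/3}\le\rho$.
\end{proof}

\subsection{Narrow and wide components}
Fix $m$ as in Lemma \ref{lem:local}. For $i\ge1$, let $X_i$ be the union of all the blocks and all the faces with $m\ge i$. An ordinary face shares an edge with at most three blocks. So each strong component $X$ of $X_i$ has at most $(1+3K)K^{11}/4\le K^{12}$ faces. By Lemma \ref{lem:top}(1), it satisfies $s(X)\le2+\frac54b_0(X)$ and \eqref{eq:S2}. Call $X$ {\bf narrow} if $b_0(X)\le7$, and {\bf wide} otherwise. Then
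\begin{align}
s(X)&\le10,& f_2(X)&\le8K&&\text{if $X$ is narrow},\label{eq:narrow}\\
s(X)&\le\tfrac32b_0(X),& f_2(X)&\le2Kb_0(X)&&\text{if $X$ is wide}.\label{eq:wide}
\end{align}
As with the components having $b\le s$ in \cite{BHK}, the narrow components need separate treatment.

Two strong components, of the same or different levels, are nested if they share an edge. Let $\mathcal W$ be the set of narrow components, of any level, which are maximal under inclusion. Its members are pairwise edge-disjoint. Each block is a narrow component of $X_i$ for large $i$, so it lies in a member of $\mathcal W$.

Let $X_i'$ be the union of the strong components of $X_i$ that lie in no member of $\mathcal W$. These components are wide, and $X_1'\supseteq X_2'\supseteq\cdots$ is eventually empty. For each face $t$ of $Z$, let $m'(t)$ be the number of $i$ with $t\in X_i'$. If $t$ lies in no member of $\mathcal W$, then $m'(t)=m(t)$.

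For $W\in\mathcal W$, let $i_W$ be the first level of which $W$ is a strong component. By maximality of $W$, we have $m'=i_W-1$ on all its faces. A face outside $W$ which shares an edge with $W$ lies in no member of $\mathcal W$, and has $m'=m\le i_W-1$.

\begin{lemma}\label{lem:wide}
We have $\sum_tm'(t)\le(20K|\rho|)^{3/2}$.
\end{lemma}

\begin{proof}
Let $e\notin H$ be an edge, and let $m_1'\ge m_2'\ge\cdots$ be the values of $m'$ on the faces containing it. We claim that
$$m_1'\le\rho(e)+\sum_{j\ge2}m_j'.$$
If $e$ lies in no member of $\mathcal W$, then $e$ is ordinary and these are the values of $m$. If $e$ has degree at least two in some $W\in\mathcal W$, then $m_1'=m_2'$. If $e$ has degree one in $W$, then $e$ is ordinary, because a block containing $e$ would lie in $W$. In this case the passage from $m$ to $m'$ lowers the largest value at $e$, which remains largest, and changes no other. This proves the claim.

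The edge $e$ has degree one in $X_i'$ exactly when $m_2'<i\le m_1'$. Its contribution to $s(X_i')$ is the number of $j\ge3$ with $m_j'\ge i$. So summing Lemma \ref{lem:concave} over $e\notin H$ and using \eqref{eq:wide} gives
$$\sum_i\phi_ib_0(X_i')\le|\rho|+\tfrac35\sum_i\phi_is(X_i')\le|\rho|+\tfrac9{10}\sum_i\phi_ib_0(X_i').$$
Thus the left side is at most $10|\rho|$. By \eqref{eq:wide} again,
$$\Big(\sum_tm'(t)\Big)^{2/3}\le\sum_tm'(t)^{2/3}=\sum_i\phi_if_2(X_i')\le20K|\rho|.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:narrow}
Let $W\in\mathcal W$. For an edge $e$ of $W$ put
$$x(e)=\rho(e)+\sum_{t\supset e,\ t\notin W}m'(t).$$
Then $m\le2^{10}\sum_{e\in W}x(e)$ on every ordinary face of $W$.
\end{lemma}

\begin{proof}
We remove the ordinary faces of $W$ one at a time. While one remains, the strong component containing it in the remaining complex does not lie in a block. By Lemma \ref{lem:top}(2), that component has an edge $e\notin H$ of degree one. A block containing $e$ would lie in $W$ and would still be intact. So $e$ is ordinary, and so is the remaining face $t$ that contains it. Remove $t$.

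Let $u$ be the largest weight removed before $t$, with $u=0$ at the start. All the other faces of $W$ at $e$ have already been removed, so the definition of $\rho(e)$ gives
$$m(t)\le x(e)+(\deg_We-1)u.$$
The new value of $u$ is therefore at most $2^{\max\{\deg_We-2,0\}}(u+x(e))$. No edge is used twice, so in the end $u\le2^{s(W)}\sum_ex(e)$. Now apply \eqref{eq:narrow}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Write $|m'|=\sum_tm'(t)$. The members of $\mathcal W$ are edge-disjoint, so the sum of $x(e)$ over all their edges is at most $|\rho|+3|m'|$. Each of them has at most $8K$ faces. By Lemma \ref{lem:narrow},
$$|m|\le|m'|+2^{13}K\big(|\rho|+3|m'|\big).$$
Lemma \ref{lem:wide} finishes the proof, since $|\rho|$ is a nonnegative integer.
\end{proof}

\section*{Appendix 1: Counting $2$-complexes}
\stepcounter{section}

We prove Theorem \ref{thm:count} first for surfaces. Bounds uniform in the genus appear in \cite{DGK}, but we need the exact rate $\gamma$ with only a polynomial loss for each unit of genus. We use the peeling procedure of Angel \cite{Angel}, which goes back to Tutte's recursion. Peeling is simplest when parallel edges are allowed. We return to simplicial triangulations by the classical substitution of $2$-gons for edges; see \cite{AS}.

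A triangulation is {\bf loopless} if each edge has distinct endpoints. Put $y=2/27$. For $\ell\ge2$, let $z(\ell)$ be the sum of $y^{\#\text{interior vertices}}$ over the loopless triangulations of an $\ell$-gon rooted at a directed boundary edge. A single edge counts as a triangulation of the $2$-gon. By \cite[Theorem 2.1 and Proposition 2.4]{AS},
\begin{equation}\label{eq:z}
z(\ell)=\frac{(2\ell-4)!}{(\ell-2)!\,\ell!}\Big(\frac94\Big)^{\ell-1}=\Theta\big(9^\ell\ell^{-5/2}\big),
\end{equation}
and the $2$-gon has $O(y^{-k}k^{-5/2})$ such triangulations with $k\ge1$ interior vertices. Note that $z(2)=9/8$, so that $yz(2)^3=1/\gamma$. Removing the face at the root gives Tutte's equation
\begin{equation}\label{eq:tutte}
z(\ell)=\mathbf 1_{\ell=2}+y\,z(\ell+1)+\sum_{i=2}^{\ell-1}z(i)z(\ell+1-i).
\end{equation}

\begin{definition}
A {\bf patch} $U$ is a finite disjoint union of loopless triangulated compact connected surfaces with nonempty boundary, orientable or not. We also allow components which are single edges, regarded as disks with boundary length two. The boundary circles are ordered, and each is rooted at a directed edge. The {\bf profile} of $U$ is the list $(\ell_1,\dots,\ell_k)$ of their lengths. We put $g(U)=k-\chi(U)$, and write $i(U)$ for the number of interior vertices.
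\end{definition}

\begin{lemma}\label{lem:peel}
There is a constant $C$ with the following property. Let $M\ge2$ and $Q=M^C$. Let $F_m(\ell_1,\dots,\ell_k)$ be the sum of $y^{i(U)}Q^{-g(U)}$ over the isomorphism types of patches with this profile and at most $m$ edges. Then for $m\le M$,
$$F_m(\ell_1,\dots,\ell_k)\le(1+1/M)^m\prod_jz(\ell_j).$$
\end{lemma}

\begin{proof}
We use induction on $m$. The cases $m=0$ and $k=0$ are clear, and we may assume that $\sum\ell_j\le2M$. Write $\ell=\ell_1$, and let $uv$ be the root of the first circle of $U$.

If $uv$ is a whole component, delete it. Otherwise remove the edge $uv$ and the interior of the triangle $uvx$ containing it. If $x$ is a boundary vertex, this divides the fan at $x$ into two parts, each possibly a single edge, and we split $x$ in two accordingly. In every case we obtain a patch $U'$ with one edge fewer. The possibilities are as follows.
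\begin{enumerate}
\item The component was a single edge. Then $\ell=2$ and the first circle disappears.
\item The vertex $x$ was interior. Then $\ell$ becomes $\ell+1$, and $i(U')=i(U)-1$.
\item The vertex $x$ was on the first circle, which splits into circles of lengths $i$ and $\ell+1-i$ with $2\le i\le\ell-1$.
\item The vertex $x$ was on the first circle, which becomes one circle of length $\ell+1$.
\item The vertex $x$ was on the $j$th circle, $j\ne1$, and the two circles merge into one of length $\ell+\ell_j+1$.
\end{enumerate}
Put the new circles first. Root the one containing the side $ux$ at $ux$, and in case (3) root the other at $xv$. The number of interior vertices changes only in case (2). In cases (3)--(5) the Euler characteristic increases by one. Hence $g(U')=g(U)$ in cases (1)--(3), and $g(U')\le g(U)-1$ in cases (4) and (5).

In each of cases (1)--(3), $U'$ determines $U$. By induction and \eqref{eq:tutte}, these cases contribute at most $B=(1+1/M)^{m-1}\prod_jz(\ell_j)$ in all.

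In cases (4) and (5), we recover $U$ from $U'$ by specifying the directed side $xv$ and, in case (5), the index and root of the lost circle. There are $M^{O(1)}$ choices. By \eqref{eq:z}, the ratios $z(\ell+1)/z(\ell)$ and $z(\ell+\ell_j+1)/(z(\ell)z(\ell_j))$ are at most $M^{O(1)}$. So these cases contribute at most $Q^{-1}M^{O(1)}B$, which is at most $B/M$ if $C$ is large enough.
\end{proof}

\begin{lemma}\label{lem:surfaces}
There are at most $\gamma^{N/2}N^{O(g+1)}$ isomorphism types of closed connected simplicial surfaces with $N$ faces and Euler characteristic $2-g$.
\end{lemma}

\begin{proof}
For each type fix a representative $S$, a root face with ordered vertices, and a direction and a side for each edge. Replace each edge by an arbitrary rooted loopless triangulation of the $2$-gon, and then remove the root face. The result is a patch $U$ with profile $(3)$ and $g(U)=g$.

Since $S$ is simplicial, any two parallel edges of $U$ lie in the same inserted $2$-gon. So the inserted faces are exactly the faces lying in a disk bounded by two parallel edges. It follows that $U$ determines the rooted surface $S$. As a rooted surface has no nontrivial automorphism, $U$ also determines the triangulation inserted in each edge.

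The surface $S$ has $3N/2$ edges and $N/2+2-g$ vertices. The sum of $y^{i(U)}$ over the patches coming from $S$ is therefore
$$y^{N/2-1-g}z(2)^{3N/2}\ge\gamma^{-N/2}.$$
Under the normalized weights, the number of interior vertices of a $2$-gon has finite mean, because $\sum k^{-3/2}<\infty$. By Markov's inequality, at least half of the sum comes from patches with at most $M$ edges, for some $M=O(N)$. Lemma \ref{lem:peel} now bounds the number of types by $6z(3)M^{Cg}\gamma^{N/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $X$ be one of the complexes being counted. Delete at most $s$ faces so that no edge has degree greater than two, and let $X'$ be the union of the remaining faces. Each deletion creates at most three edges of degree one, loses at most three vertices, and increases the number of strong components by at most two. So $X'$ has $O(\kappa)$ strong components and $b(X')=O(\kappa)$. By \eqref{eq:euler}, $f_0(X')\ge N/2-O(\kappa)$.

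Glue disjoint copies of the faces of $X'$ along its edges of degree two. This gives a surface $\Sigma$, which is simplicial because $\Sigma\to X'$ is bijective on edges and faces. Cone off each boundary circle with a new vertex. We obtain a closed simplicial surface $S$ with $O(\kappa)$ components and $N+O(\kappa)$ faces, and also $f_2(S)\le4N$. Moreover
$$\chi(S)=f_0(S)-f_2(S)/2\ge f_0(X')-N/2-O(\kappa)\ge-O(\kappa).$$
So the numbers $g+1$ of the components of $S$ sum to $O(\kappa)$. Choosing the size and Euler characteristic of each component and applying Lemma \ref{lem:surfaces}, we find at most $\gamma^{N/2}(2N)^{O(\kappa)}$ possibilities for $S$.

Each component has $\chi\le2$, so $f_0(S)\le N/2+O(\kappa)$ and hence $f_0(S)-f_0(X')=O(\kappa)$. Thus $X$ is recovered from $S$ by deleting the stars of $O(\kappa)$ cone vertices, making $O(\kappa)$ identifications of vertices, and adding $O(\kappa)$ vertices and faces. Each operation involves $(2N)^{O(1)}$ choices.
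\end{proof}

\section*{Appendix 2: Local-to-global}
\stepcounter{section}

It remains to deduce Theorem \ref{thm:iso} from Lemma \ref{lem:local}. This is a form of Gromov's local-to-global principle \cite{Gromov}. Lemma \ref{lem:local} applies to any small set of faces of a diagram, whether or not it forms a disk, so a standard use of planar separators is enough.

\begin{theorem}[Lipton and Tarjan {\cite[Theorem 2]{LT}}]\label{thm:LT}
For every $k\ge1$, every planar graph with $A$ vertices has a set of $O(A/\sqrt k)$ vertices whose removal leaves components with at most $k$ vertices each.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Let $D$ be the diagram, and suppose that $A$ of its faces map to ordinary faces. Join two of these when they share an edge of $D$. This defines a planar graph of maximum degree at most three. Apply Theorem \ref{thm:LT} with $k=K^{11}/4$, and regard each removed vertex as a part on its own. This partitions the $A$ faces into parts $R$ with $|R|\le k$, so that $O(A/\sqrt k)$ edges of $D$ lie between different parts.

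Call a side of a face of $R$ loose if it maps to an ordinary edge and is not shared with another face of $R$. Let $r_R$ be the number of loose sides. Every face of $Z$ containing an ordinary edge is ordinary. So a loose side lies either on the boundary of $D$ or between two parts, and
$$\sum_Rr_R\le r+O(A/\sqrt k).$$

Let $m_R(t)$ be the number of faces of $R$ mapping to $t$, and let $\rho_R$ be the defect of this weighting. Let $e$ be an ordinary edge of a face $t$. Each face of $R$ over $t$ has exactly one side over $e$. Since $D$ is reduced, that side is either loose or shared with a face of $R$ over some $t'\ne t$ containing $e$. Distinct faces over $t$ have distinct partners. Hence $\rho_R(e)$ is at most the number of loose sides over $e$, and $|\rho_R|\le r_R$.

By Lemma \ref{lem:local},
$$|R|\le k^{1/3}|R|^{2/3}=O\big(k^{1/3}K^{5/3}r_R\big)=O\big(K^{16/3}r_R\big).$$
Summing over the parts gives
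$$A\le O(K^{16/3})\,r+O(K^{-1/6})\,A.$$
For $K$ larger than an absolute constant, the last term is at most $A/2$, and $A\le K^6r$.
\end{proof}

\end{document}
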